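\documentclass[10pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Superpolynomial resolvent growth under parabolic trapping:\\ the Helmholtz equation outside two and three convex obstacles}
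\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the high-frequency growth of the cut-off Dirichlet resolvent outside a union of disjoint convex bodies. Such an obstacle has no elliptic closed rays, and the known estimates for hyperbolic and parabolic trapping suggest that the growth should be at most polynomial in the wavenumber $k$. We prove that this is true for two bodies and false for three.

Outside any two convex bodies in two or three dimensions the cut-off resolvent is $O(k)$, with no assumption on smoothness or curvature. In contrast, for every $\sigma<1/9$ there are three $C^\infty$ convex bodies in the plane for which its norm exceeds $\exp(k^\sigma)$ along a sequence of wavenumbers. The quasimodes responsible concentrate on a band of parabolic rays. They are confined by a self-imaging (Talbot) effect, which reverses the sign of the dispersion and makes a defocusing wall act as a focusing one. Consequently convex obstacles can have resonances superpolynomially close to the real axis, can have no polynomial rate of local energy decay, and can violate the polynomial stability hypothesis used in the analysis of $hp$-finite and boundary element methods.
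\end{abstract}

\section{Introduction}

\subsection{Context and informal description of the results}

Let $\Omega\subset\R^d$, $d=2,3$, be the connected exterior of a bounded Lipschitz obstacle, and let $\Gamma:=\partial\Omega$. For $k>0$ and compactly supported $f\in L^2(\Omega)$, let $u=R(k)f$ be the outgoing solution of
\begin{equation}\label{eq:helm}
\Delta u+k^2u=-f\quad\text{in }\Omega,\qquad u=0\quad\text{on }\Gamma .
\end{equation}
We are interested in the $L^2(\Omega)\to L^2(\Omega)$ norm of $\chi R(k)\chi$, $\chi\in C_c^\infty(\R^d)$, as $k\to\infty$.

The known results for trapping obstacles are organised by the stability of the trapped rays.
\begin{itemize}
\item \emph{Elliptic} rays can produce exponential or stretched-exponential growth \cite{BCGLL,CaPo}. For smooth obstacles the growth is never faster than $\re^{Ck}$ \cite{Bu98}.
\item For the \emph{hyperbolic} trapping between smooth convex bodies of positive curvature, the bound is $Ck^{-1}\log k$ under Ikawa's conditions \cite{Ik88,Bu04}. In the plane only his no-eclipse condition is needed \cite{Va}.
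\item For \emph{parabolic} trapping, Chandler-Wilde, Spence, Gibbs and Smyshlyaev \cite{CSGS} proved the bound $Ck$ for a class of obstacles that includes two parallel squares or cubes.
\end{itemize}
The class in \cite{CSGS} is defined by a sign condition on a particular vector field, and that paper leaves a general question behind it. Is the resolvent polynomially bounded whenever the trapping is only hyperbolic or parabolic? This matters in numerical analysis, since a polynomial bound is the hypothesis under which $hp$-methods are proved to be free of pollution \cite{MeSa,LoMe}.

Unions of disjoint convex bodies are the natural test case. (A \emph{convex body} is a compact convex set with nonempty interior.) Reflection in such a body never focuses. In the plane, the linearised return map of a closed ray with transversal reflections is, up to sign, a product of matrices $\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\b&1\end{smallmatrix}\right)$ with $a,b\geq0$. Its trace has modulus at least $2$, so the ray is hyperbolic or parabolic. There is also no concave boundary to carry whispering-gallery modes. Our main result shows that the answer depends on the number of bodies.

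\begin{theorem}\label{thm:main}
\emph{(a)} Let the obstacle be the union of two disjoint convex bodies in $\R^d$, $d=2,3$. Given $\chi\in C_c^\infty(\R^d)$ and $k_0>0$, there is $C>0$ such that
\[
\|\chi R(k)\chi\|\leq Ck\quad\text{for all }k\geq k_0 .
\]
\emph{(b)} For every $0<\sigma<1/9$ there are three pairwise disjoint convex bodies in $\R^2$ with $C^\infty$ boundaries, a function $\chi\in C_c^\infty(\R^2)$, and a sequence $k_j\to\infty$ such that
\[
\|\chi R(k_j)\chi\|\geq\exp(k_j^\sigma).
\]
\end{theorem}

Part (b) is the main contribution. To our knowledge it is the first example of superpolynomial growth outside disjoint convex obstacles. Part (a) extends the estimate of \cite{CSGS} from two squares or cubes to every convex pair, and shows that the number three in (b) cannot be lowered.

With four bodies the example is very simple. Take two parallel squares, and put a small square and a superellipse in the gap between them (Figure \ref{fig}(a)). The resolvent, which was $O(k)$, now exceeds $\exp(k^{1/37})$ along a sequence.

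\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.6]
\filldraw[fill=black!15] (-3,3)--(-3,1.57)--(3,1.57)--(3,3);
\filldraw[fill=black!15] (-3,-3)--(-3,-1.57)--(3,-1.57)--(3,-3);
\filldraw[fill=black!15] (-2,-0.5) rectangle (-1,0.5);
\filldraw[fill=black!15,rounded corners=6pt] (1,-1) rectangle (3,1);
\foreach \x in {-1,-0.5,0,0.5,1} \draw[dashed] (\x,-1.57)--(\x,1.57);
\node at (-4,2.6) {(a)};
\end{tikzpicture}\hspace{2cm}
\begin{tikzpicture}[scale=0.75]
\filldraw[fill=black!15] (-1.3,1.95)--(0.8,2.65)--(0.7,2.95)--(-1.4,2.25)--cycle;
\filldraw[fill=black!15] (-1.3,-1.95)--(0.8,-2.65)--(0.7,-2.95)--(-1.4,-2.25)--cycle;
\filldraw[fill=black!15] (0,1.43)--(0,-1.43)--(0.142,-1.998)--(0.47,-2.40)--(0.9,-2.2)--(0.9,2.2)--(0.47,2.40)--(0.142,1.998)--cycle;
\draw[dashed] (0.42,2.34)--(0.26,2.47)--(-0.88,-2.09)--(0,0)--(-0.88,2.09)--(0.26,-2.47)--(0.42,-2.34);
\node at (-2.2,2.6) {(b)};
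\end{tikzpicture}
\caption{(a) The four bodies of Example \ref{ex:four}, with the large squares shown in part. (b) Sketch of the three bodies of \S\ref{sec:three}, before their corners are rounded, with the central ray of the band.}\label{fig}
\end{figure}

\subsection{Statement of the quasimode theorem}

\subsubsection{Geometric definitions}

Let $\T:=\R/2\pi\Z$, and write $|z|$ for the distance from $z\in\T$ to $0$. We describe a band of parallel closed rays by unfolding it onto a flat cylinder with coordinates $(z,y)$, where $z$ is arclength along the rays.

\begin{definition}[Folding]\label{def:fold}
Let $J$ be a bounded open interval. Suppose that $\T\times J$ is cut into trapezoids by finitely many straight segments with disjoint closures, called \emph{creases}, each joining its two boundary circles. A \emph{folding} is a continuous map $\iota:\T\times J\to\R^2$ that is an isometry on each trapezoid, changes orientation across each crease, and has a different direction $\partial_z\iota$ on each trapezoid.
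\end{definition}

\begin{definition}[Grazed band]\label{def:band}
Let $p$ be a positive even integer. A planar domain $\Omega$ contains a \emph{grazed band of order $p$} if, after a dilation, there are $W>0$, a folding $\iota$ with $[0,W]\subset J$, a point $z_0\in\{0,\pi\}$, and a function $G(z)=g_0z^p+O(z^{p+1})$, real-analytic near $0$ with $g_0>0$, such that:
\begin{enumerate}
\item[(i)] $\iota$ maps $\T\times[0,W]$ into $\overline\Omega$, and maps the parts of the creases in this set into $\Gamma$;
\item[(ii)] $\iota(z,0)\in\Gamma$ for $z$ near $z_0$;
\item[(iii)] $(0,W)$ lies on no crease, and for $z$ near $0$ we have $\iota(z,W+G(z))\in\Gamma$ and $\iota(z,y)\in\overline\Omega$ for $W\leq y\leq W+G(z)$.
\end{enumerate}
We call $\iota(\T\times[0,W])$ the \emph{band}.
\end{definition}

The rays $z\mapsto\iota(z,y)$, $0<y<W$, reflect only in flat parts of $\Gamma$, and so are parabolic. One edge of the band runs along a flat piece of $\Gamma$, which may be arbitrarily short. The other edge touches a convex piece of $\Gamma$ to order $p$. Everywhere else the sides of the band may be open.

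\begin{example}[Three squares and a superellipse]\label{ex:four}
Let the obstacle consist of the two squares $\{|x_1|\leq3,\ \pi/2\leq\pm x_2\leq\pi/2+6\}$, the square $[-2,-1]\times[-\frac12,\frac12]$, and the body $\{(x_1-2)^p+x_2^p\leq1\}$. Its exterior contains a grazed band of order $p$, with $W=2$, $z_0=0$, $\iota(z,y)=(y-1,\arcsin\sin z)$ and $G(z)=1-(1-z^p)^{1/p}$.
\end{example}

\subsubsection{Quasimodes}

\begin{theorem}[Quasimodes on a grazed band]\label{thm:quasi}
Let $\Omega\subset\R^2$ be a Lipschitz domain containing a grazed band of order $p\geq8$. Let $\cU$ be a bounded neighbourhood of the band, and let
\[
0<\sigma<\sigma_p:=\frac19-\frac{2}{3p}.
\]
Then for all large integers $j$ there are $k_j\asymp j^3$ and $u_j\in H_0^1(\Omega)$, supported in $\cU$, such that
\[
\|u_j\|_{L^2(\Omega)}=1,\qquad\|(\Delta+k_j^2)u_j\|_{L^2(\Omega)}\leq\exp(-k_j^\sigma).
\]
\end{theorem}

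No arithmetic condition is imposed on the dimensions of the band. Since $\sigma_8=1/36$, the theorem gives the statement made above about Figure \ref{fig}(a).

\subsection{Discussion of related results}

\paragraph{Degenerate trapping.} Ikawa \cite{Ik85} showed that two convex bodies whose curvatures vanish at the closest points can have resonances converging to the real axis. For rotationally symmetric metrics, degenerate unstable trapping, including a flat cylinder, costs only a power of $k$ \cite{ChWu,Ch}. Theorem \ref{thm:main}(b) shows that the absence of focusing does not give such a bound in general. Arbitrarily fast growth is possible for compact obstacles with no regularity \cite{SaCh}, whereas our obstacles are smooth. Our wavenumbers are sparse, in agreement with the polynomial bound of \cite{LSW}, which holds outside a set of wavenumbers of small measure.

\paragraph{Origins of the methods.} The self-imaging of periodic wave fields and of multimode waveguides is classical in optics \cite{BeKl,SoPe}. Fishman, Guarneri and Rebuzzini \cite{FGR} observed that, near a quantum resonance, the kicked rotor follows an effective classical dynamics that is different from the true one and can have stable islands. Our construction finds an effect of this kind in obstacle scattering. Its arithmetic input is a parabola of lattice points that nearly osculates an ellipse, in the spirit of Jarn\'ik \cite{Ja}, and the localisation estimates are of Agmon and Combes--Thomas type \cite{CoTh}.

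The proof of Theorem \ref{thm:main}(a) follows the multiplier scheme of \cite{CSGS} with a different vector field. Near the obstacle this field is the gradient of half the squared distance to a segment. Multipliers built from the distance to a convex set go back to Bloom and Kazarinoff \cite{BlKa}.

\paragraph{What is not proved.} We do not claim that either exponent in Theorem \ref{thm:main} is optimal. Our examples have flat faces and violate the no-eclipse condition. In three dimensions we obtain superpolynomial growth only for convex bodies that touch (Remark \ref{rem:3d}).

\subsection{Consequences for wave decay and for numerical analysis}

Let $B_R$ be a ball centred at $0$ containing the obstacle, and set $\Omega_R:=\Omega\cap B_R$. We use two quantities from \cite[\S\S1.4, 1.5]{CSGS}. The first is the inf-sup constant $\beta_R$ of the variational formulation of \eqref{eq:helm} on $\Omega_R$, in the norm $(\|\nabla u\|^2+k^2\|u\|^2)^{1/2}$. The second is the combined-field operator $A'_{k,\eta}=\frac12I+D_k'-\ri\eta S_k$ on $L^2(\Gamma)$, where $\eta$ is a fixed nonzero real multiple of $k$.

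\begin{corollary}\label{cor:main}
Let $\Omega$ be an exterior domain as in Theorem \ref{thm:quasi}, let $0<\sigma<\sigma_p$, and let $\chi=1$ near the band. Then there is a sequence $k_j\asymp j^3$ such that the following hold.
\begin{enumerate}
\item[(i)] For large $j$ there is a resonance $\zeta_j$ with $|\Re\zeta_j-k_j|\leq1$ and $|\Im\zeta_j|\leq\exp(-k_j^\sigma)$.
\item[(ii)] With $\Delta$ the Dirichlet Laplacian on $\Omega$,
\[
\limsup_{t\to\infty}\,(\log t)^{2/\sigma}\,\big\|\chi\cos(t\sqrt{-\Delta})(1-\Delta)^{-1}\chi\big\|>0 .
\]
\item[(iii)] For $k=k_j$ and $j$ large, both $\beta_R^{-1}$ and $\|(A'_{k,\eta})^{-1}\|_{L^2(\Gamma)\to L^2(\Gamma)}$ are at least $\exp(k^\sigma)$.
\end{enumerate}
\end{corollary}

In particular, the polynomial stability assumed in \cite{MeSa,LoMe} cannot be inferred from smoothness and convexity of the individual scatterers.

\subsection{Outline of the paper}

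Section \ref{sec:prelim} recalls a Morawetz inequality and introduces a weighted operator norm. We prove Theorem \ref{thm:quasi} in \S\ref{sec:quasi}, and deduce Theorem \ref{thm:main}(b) and Corollary \ref{cor:main} in \S\ref{sec:three}. Theorem \ref{thm:main}(a) is proved in \S\ref{sec:two}, which is independent of \S\S\ref{sec:quasi}--\ref{sec:three}. We write $a\lesssim b$ if $a\leq Cb$ with $C$ independent of the wavenumber, and $a\asymp b$ if $a\lesssim b\lesssim a$.

\section{Preliminaries}\label{sec:prelim}

\subsection{A Morawetz inequality}

Let $n$ be the unit normal on $\Gamma$ pointing into $\Omega$.

\begin{lemma}\label{lem:mor}
Let $d=2,3$ and $u=R(k)f$, with $f$ supported in $B_R$. Let $Z$ be a real Lipschitz vector field with $Z(x)=x$ near $\partial B_R$ and $Z\cdot n\geq0$ almost everywhere on $\Gamma$. Then
\begin{multline}\label{eq:mor}
\int_{\Omega_R}\Big[2\Re\sum_{i,j}\partial_iZ_j\,\partial_iu\,\overline{\partial_ju}+(\nabla\cdot Z-d+1)\big(k^2|u|^2-|\nabla u|^2\big)\Big]\rd x\\
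\leq2\Re\int_{\Omega_R}\Big(Z\cdot\nabla\bar u+\ri kR\bar u+\frac{d-1}{2}\bar u\Big)f\rd x .
\end{multline}
Moreover, with norms in $L^2(\Omega_R)$,
\begin{equation}\label{eq:green}
\|\nabla u\|^2\leq k^2\|u\|^2+\|f\|\|u\|.
\end{equation}
\end{lemma}

\begin{proof}
Use the integrated Morawetz identity \cite[Lemma 2.2]{CSGS} with $2\alpha=d-1$ and $\beta=R$, as in the proof of \cite[Lemma 3.1]{CSGS}. The identity is stated for $C^1$ fields, and extends to Lipschitz fields by mollification and dominated convergence. The term on $\Gamma$ is $\int_\Gamma(Z\cdot n)|\partial_nu|^2\geq0$, and the term on $\partial B_R$ has the favourable sign by \cite[Lemma 2.4]{CSGS}. Dropping both gives \eqref{eq:mor}. The inequality \eqref{eq:green} is \cite[Lemma 2.6]{CSGS}.
\end{proof}

\subsection{A weighted operator norm}\label{sec:norm}

Fix $s\in(0,1)$, and let $N\geq1$ and $0<r\leq1$ be parameters. We work in $L^2(\T)$ and set $D:=-\ri\partial_z$. A \emph{weight} is a bounded operator $\phi$ of one of the following two kinds, with complex values allowed:
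\begin{itemize}
\item multiplication by a function satisfying $|\phi(z)-\phi(z')|\leq(N|z-z'|)^s$;
\item a Fourier multiplier $\phi(D)$ satisfying $|\phi(n)-\phi(n')|\leq(r|n-n'|)^s$.
\end{itemize}
For a bounded operator $S$ define
\[
\|S\|_*:=\sup_\phi\|\re^\phi S\re^{-\phi}\|.
\]
This norm dominates the operator norm, is submultiplicative, and is unchanged by taking adjoints. We write $O_*(a)$ for an operator with $\|\cdot\|_*\lesssim a$. If $\phi$ is a weight then so is $\tau\phi$ for complex $|\tau|\leq1$. The Schwarz lemma therefore gives
\begin{equation}\label{eq:schwarz}
\|\re^{\tau\phi}S\re^{-\tau\phi}-S\|\leq2|\tau|\,\|S\|_*,\qquad|\tau|\leq1 .
\end{equation}

Fix $\kappa\in(1,1/s)$ and a function $\vartheta:\R\to[0,1]$ of Gevrey class $\kappa$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$.

\begin{lemma}\label{lem:gevrey}
Let $F$ be holomorphic with $|F|\leq1$ in the disc $\{|w|<3\}$, and let $v$ be either $\vartheta F$ or $(\vartheta F)'$. Then $\|v(z/r)\|_*+\|v(D/N)\|_*\leq C$, with $C$ independent of $F$, $N$ and $r$. Here $v(z/r)$ is defined on $[-\pi,\pi]$ and extended periodically.
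\end{lemma}

\begin{proof}
By Cauchy's estimates and Leibniz's rule, $|v^{(j)}|\leq C^{j+1}(j!)^\kappa$. Integration by parts then gives $|\hat v(\zeta)|\lesssim\exp(-c|\zeta|^{1/\kappa})\lesssim\exp(-2|\zeta|^s)$. From the definition of a weight, $\|\re^{\ri jz}\|_*\leq\re^{|rj|^s}$ and $\|\re^{\ri tD}\|_*\leq\re^{|Nt|^s}$. The result follows on inserting these bounds into
\[
v(z/r)=\frac{r}{2\pi}\sum_{j\in\Z}\hat v(rj)\re^{\ri jz},\qquad
v(D/N)=\frac1{2\pi}\int_\R\hat v(\zeta)\re^{\ri\zeta D/N}\rd\zeta .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:quasi} on quasimodes}\label{sec:quasi}

\subsection{The idea of the proof}

This subsection is motivation only. On the unfolded band we superpose the exact solutions
\[
\re^{\ri(m+n)z}\sin(\xi(n)y),\qquad\xi(n)=\sqrt{k^2-(m+n)^2},
\]
over a short range of integers $n$. We take $\xi(0)\asymp k^{2/3}$, so these waves make an angle of order $k^{-1/3}$ with the parabolic rays. On the curved wall they are proportional to $\sin(W\xi(n)+\xi(n)G(z))$. The function $W\xi(n)$ is concave and $G$ is convex. Their sum has a saddle, which expresses the instability of the rays.

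However, only the values of $W\xi(n)$ \emph{modulo $\pi$ at integers $n$} matter. For angles of order $k^{-1/3}$ the quadratic Taylor coefficient of $W\xi(n)$ is of order one, and we can arrange that it equals $-\pi+\epsilon$ with $\epsilon>0$ small. The term $-\pi n^2$ is then invisible, and the term $+\epsilon n^2$ that remains is convex. The boundary condition becomes, approximately, an eigenvalue problem for the anharmonic oscillator
\[
\epsilon D^2+\xi(0)G(z).
\]
Its ground state is localised near $z=0$. The resulting wave fills the band, but its Cauchy data on the edges are negligible except at the two places where there is a wall. The rest of the edges can therefore be left open.

To make this rigorous we avoid asymptotic expansions. Green's identity turns the exact boundary condition into a Hermitian matrix, and we choose $k$ so that its least eigenvalue vanishes (Lemmas \ref{lem:AB} and \ref{lem:null}). Two weighted estimates localise the null vector (Lemma \ref{lem:loc}). We then fold the solution into $\Omega$ (\S\ref{sec:fold}).

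\subsection{The choice of wavenumbers}

A dilation changes $k$ and the error by constant factors, which are absorbed by working with a slightly larger $\sigma$. So we may assume that no dilation is needed in Definition \ref{def:band}. Fix $s\in(0,1)$ with $\sigma<s\sigma_p$, and put $\rho:=W/\pi$.

The large parameter is an integer $q$, with parity chosen so that
\begin{equation}\label{eq:parity}
(q+1)\pi=z_0\quad\text{in }\T .
\end{equation}
All statements below are for sufficiently large $q$. Set
\[
\eps:=\frac1{\log q},\qquad N:=\lfloor\eps q^{1/3}\rfloor,\qquad
l_0:=\Big\lfloor\frac{q^2}{2}\Big(1-\frac{\eps}{\pi N^2}\Big)^{-1}\Big\rfloor,\qquad
m:=\Big\lfloor\frac{ql_0}{\rho^2}\Big\rfloor,
\]
\[
\lambda:=\frac{l_0}{\rho},\qquad r:=\Big(\frac\eps\lambda\Big)^{1/p},\qquad L:=Nr .
\]
Then
\begin{equation}\label{eq:sizes}
\lambda\asymp q^2,\qquad m\asymp q^3,\qquad L\asymp\eps^{1+1/p}q^{1/3-2/p}.
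\end{equation}
Since $p>6$, the quantity $L$ grows like a positive power of $q$. The norm $\|\cdot\|_*$ is taken with these values of $s$, $N$ and $r$.

The wavenumber depends on one more parameter, $\mu\in[-\eps,\eps]$:
\[
l:=l_0-\frac\mu\pi,\qquad k:=\Big(m^2+\frac{l^2}{\rho^2}\Big)^{1/2}\asymp q^3,\qquad\xi(n):=\big(k^2-(m+n)^2\big)^{1/2}.
\]
All estimates are uniform in $\mu$.

\begin{lemma}[Reversal of the dispersion]\label{lem:phase}
The function $\xi$ is holomorphic in the disc $|n|<3N$, and is real for real $n$. In this disc $\xi(n)/\lambda=1+O(\eps)$ and
\begin{equation}\label{eq:phase}
W\xi(n)=\pi(l_0-qn-n^2)+\delta_0(n),\qquad\delta_0(n)=\eps\frac{n^2}{N^2}-\mu+O(\eps^3).
\end{equation}
\end{lemma}

\begin{proof}
We have $\rho\,\xi(n)=l\sqrt{1-X}$ with $X=\rho^2(2mn+n^2)/l^2$. Since $\rho^2m=ql+O(q)$ and $l\asymp q^2$,
\[
X=\frac{2qn}{l}+O(Nq^{-3})=O(N/q).
\]
This gives the first assertions. Taylor expansion of the square root gives
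\[
\rho\,\xi(n)=l-qn-\frac{q^2}{2l}n^2+O(N^3/q).
\]
Finally, $q^2/(2l)=1-\eps/(\pi N^2)+O(q^{-2})$ and $N^3/q\leq\eps^3$. Multiplying by $\pi$ gives \eqref{eq:phase}.
\end{proof}

\subsection{Reduction to a Hermitian matrix}

Let $\Pi$ be the orthogonal projection onto the space $\mathcal P$ of trigonometric polynomials $h=\sum_{|n|\leq N}h_n\re^{\ri nz}$. For $h\in\mathcal P$ define
\begin{equation}\label{eq:U}
U_h(z,y):=\sum_{|n|\leq N}(-1)^{l_0+(q+1)n}h_n\re^{\ri(m+n)z}\sin(\xi(n)y).
\end{equation}
This function solves $(\Delta+k^2)U_h=0$ on $\T\times\R$ and vanishes on $y=0$. Because $n^2\equiv n$ modulo $2$, \eqref{eq:phase} gives
\begin{equation}\label{eq:Utop}
U_h(z,W+t)=\re^{\ri mz}\sum_{|n|\leq N}h_n\re^{\ri nz}\sin\big(\delta_0(n)+\xi(n)t\big).
\end{equation}

We extend the symbols that occur here to all $n\in\Z$. With $\vartheta_n:=\vartheta(n/N)$, let $\delta$, $\gamma$ and $M$ be the Fourier multipliers with symbols
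\[
\delta(n)=\vartheta_n\delta_0(n)+(1-\vartheta_n)\eps,\qquad
\gamma(n)=1+\vartheta_n\Big(\frac{\xi(n)}\lambda-1\Big),\qquad M(n)=m+\vartheta_nn .
\]
By Lemmas \ref{lem:gevrey} and \ref{lem:phase},
\begin{equation}\label{eq:mult}
\delta=O_*(\eps),\qquad\gamma=I+O_*(\eps),\qquad M=O_*(m).
\end{equation}
From \eqref{eq:U} and \eqref{eq:parity} we also have
\begin{equation}\label{eq:bottom}
\partial_yU_h(z,0)=(-1)^{l_0}\lambda\,\re^{\ri mz}(\gamma h)(z-z_0).
\end{equation}

We use two walls, $y=W+V_0(z)/\lambda$ and $y=W+V_1(z)/\lambda$, where
\[
V_0(z):=\lambda\,\vartheta(z/r)G(z),\qquad V_1(z):=V_0(z)+\eps\big(1-\vartheta(z/r)\big).
\]
Both agree with the true wall $y=W+G(z)$ for $|z|\leq r$. The first will bound the support of the quasimode. The second is auxiliary, and supplies a confining potential. Indeed, since $\lambda r^p=\eps$,
\begin{equation}\label{eq:V}
0\leq V_1(z)\lesssim\eps r^{-2}|\re^{\ri z}-1|^2\quad\text{on }\T,\qquad V_1(z)\gtrsim\eps\quad\text{for }|z|\geq r/2 .
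\end{equation}

\begin{lemma}[Cauchy data on the walls]\label{lem:AB}
For $V\in\{V_0,V_1\}$ there are operators
\[
B_V=\delta+V+O_*(\eps^2),\qquad A_V=I+O_*(\eps)
\]
on $L^2(\T)$ such that, for $h\in\mathcal P$ and on the curve $y=W+V(z)/\lambda$,
\begin{equation}\label{eq:cauchy}
U_h=\re^{\ri mz}B_Vh,\qquad\big(\partial_y-\lambda^{-1}V'\partial_z\big)U_h=\lambda\,\re^{\ri mz}A_Vh .
\end{equation}
The operator $\Pi A_V^*B_V\Pi$ is self-adjoint.
\end{lemma}

\begin{proof}
Define
\[
B_V:=\sum_{j\geq0}\frac{V^j}{j!}\gamma^j\sin\Big(\delta+\frac{j\pi}2\Big),\qquad
A_V:=\sum_{j\geq0}\frac{V^j}{j!}\gamma^{j+1}\cos\Big(\delta+\frac{j\pi}2\Big)-\ri\lambda^{-2}V'B_VM .
\]
Then \eqref{eq:cauchy} follows by expanding \eqref{eq:Utop} and its first derivatives in powers of $t$.

Lemma \ref{lem:gevrey}, applied to a constant multiple of $F(w)=r^{-p}G(rw)$, shows that $V=O_*(\eps)$ and $V'=O_*(\eps/r)$. Together with \eqref{eq:mult}, this gives the formula for $B_V$ and shows that the series in $A_V$ equals $I+O_*(\eps)$. The last term of $A_V$ is $O_*(\eps^2m\lambda^{-2}r^{-1})$. This is $O_*(\eps^2)$, because $m\lambda^{-2}\asymp q^{-1}$ and $r^{-1}\leq N\leq q$.

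The differential expression in \eqref{eq:cauchy}, multiplied by $\mathrm dz$, is the outward normal derivative multiplied by arclength. For $h,h'\in\mathcal P$, apply Green's second identity to $U_h$ and $\overline{U_{h'}}$ on $\{0<y<W+V/\lambda\}$. Both functions vanish on $y=0$ and $k$ is real, so $\langle A_Vh,B_Vh'\rangle=\langle B_Vh,A_Vh'\rangle$. This is the last assertion.
\end{proof}

Set
\begin{equation}\label{eq:T}
T:=A_{V_1}^*B_{V_1}=\delta+V_1+O_*(\eps^2).
\end{equation}

\begin{lemma}[Choice of $\mu$]\label{lem:null}
There are $\mu=O(\eps^2)$ and $h\in\mathcal P$ with $\|h\|=1$ such that $\Pi Th=0$.
\end{lemma}

\begin{proof}
Let $e(\mu)$ be the least eigenvalue of the Hermitian matrix $\Pi T\Pi$ on $\mathcal P$. It depends continuously on $\mu$. By \eqref{eq:T} and \eqref{eq:phase},
\[
e(\mu)=e_0-\mu+O(\eps^2),
\]
where $e_0\geq0$ is the least eigenvalue of $\eps(D/N)^2+\Pi V_1\Pi$ on $\mathcal P$.

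To estimate $e_0$, take the trial function with coefficients $(1-|n|/K)_+$, where $K:=\lceil(N/r)^{1/2}\rceil\leq N$. Multiplication by $\re^{\ri z}-1$ takes differences of consecutive coefficients. Hence \eqref{eq:V} and \eqref{eq:sizes} give
\[
e_0\lesssim\eps\Big(\frac{K^2}{N^2}+\frac1{r^2K^2}\Big)\lesssim\frac\eps L\lesssim\eps^2 .
\]
Thus $e(\mu)=-\mu+O(\eps^2)$ changes sign on $[-\eps,\eps]$, and vanishes at some $\mu=O(\eps^2)$. Take $h$ to be a corresponding unit eigenvector.
\end{proof}

\subsection{Localisation}

From now on $\mu$ and $h$ are those of Lemma \ref{lem:null}. This fixes $k$. Put
\[
\cE:=\exp\big(-\eps(L/2)^s\big).
\]

\begin{lemma}\label{lem:loc}
We have $\|B_{V_1}h\|\lesssim\cE$. Moreover, for every operator $S$,
\begin{equation}\label{eq:loc}
\|Sh\|_{L^2(|z|\geq r)}\lesssim\|S\|_*\,\cE .
\end{equation}
\end{lemma}

\begin{proof}
For a weight $\phi$ write $T_\phi:=\re^{\eps\phi}T\re^{-\eps\phi}$. Since $T=O_*(\eps)$, we have $\|T_\phi\|\lesssim\eps$. By \eqref{eq:schwarz} and \eqref{eq:T}, also $T_\phi=\delta+V_1+O(\eps^2)$ in operator norm. Since $\mu=O(\eps^2)$, the symbol of $\delta$ satisfies $\delta(n)\geq\eps\min(n^2/N^2,1)-C\eps^2$. With \eqref{eq:V}, this gives, for all $w\in L^2(\T)$,
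\begin{equation}\label{eq:coercive}
\Re\langle T_\phi w,w\rangle\geq c\eps\big(\|1_{|D|\geq N/2}\,w\|^2+\|1_{|z|\geq r/2}\,w\|^2\big)-C\eps^2\|w\|^2 .
\end{equation}

We use the two weights
\[
\phi_1(n):=\min\{r(|n|-N/2)_+,\,L/2\}^s,\qquad\phi_2(z):=\min\{N(|z|-r/2)_+,\,L/2\}^s,
\]
and set $w_i:=\re^{\eps\phi_i}h$. The weight $\phi_1$ vanishes for $|n|\leq N/2$, and $\phi_2$ vanishes for $|z|\leq r/2$. Hence $\|1_{|D|<N/2}\,w_1\|\leq1$ and $\|1_{|z|<r/2}\,w_2\|\leq1$. For small $\eps$, \eqref{eq:coercive} therefore yields
\begin{equation}\label{eq:agmon}
\|w_i\|^2\lesssim1+\eps^{-1}\big|\langle\re^{\eps\phi_i}Th,w_i\rangle\big|,\qquad i=1,2 .
\end{equation}

\emph{Localisation in frequency.} For $i=1$ the inner product in \eqref{eq:agmon} vanishes, because $\re^{\eps\phi_1}w_1\in\mathcal P$ and $\Pi Th=0$. So $\|w_1\|\lesssim1$. The function $Th$ contains only frequencies $|n|>N$, and there $\re^{\eps\phi_1}=\cE^{-1}$. Thus
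\begin{equation}\label{eq:Th}
\|Th\|=\cE\,\|T_{\phi_1}w_1\|\lesssim\eps\cE .
\end{equation}
The operator $A_{V_1}^*=I+O(\eps)$ has a uniformly bounded inverse, so $\|B_{V_1}h\|\lesssim\cE$.

\emph{Localisation in space.} We have $\re^{\eps\phi_2}\leq\cE^{-1}$, with equality for $|z|\geq r$. By \eqref{eq:agmon} and \eqref{eq:Th}, $\|w_2\|^2\lesssim1+\|w_2\|$, and so $\|w_2\|\lesssim1$. Finally,
\[
\|Sh\|_{L^2(|z|\geq r)}\leq\cE\,\|\re^{\eps\phi_2}S\re^{-\eps\phi_2}w_2\|\lesssim\|S\|_*\,\cE .\qedhere
\]
\end{proof}

\subsection{Folding the solution into $\Omega$, and the end of the proof}\label{sec:fold}

Call a quantity \emph{negligible} if it is $O(k^C\cE^c)$ for some constants $C,c>0$. By \eqref{eq:sizes}, we have $\eps L^s\gtrsim k^{s\sigma_p}(\log k)^{-3}$. Since $\sigma<s\sigma_p$, a negligible quantity is at most $\exp(-k^\sigma)$ for large $q$.

\paragraph{Step 1: a quasimode on the cylinder.} Let $U:=U_h$, $g:=V_0/\lambda$, and
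\[
\cD:=\{(z,y):z\in\T,\ 0<y<W+g(z)\}.
\]
The function $g$ is supported in $|z|\leq2r$, where $0\leq g\leq G$. So $\iota(\overline\cD)\subset\overline\Omega$ by Definition \ref{def:band}.

Let $b(z):=U(z,W+g(z))=\re^{\ri mz}B_{V_0}h$. For $|z|\leq r$ the two walls coincide, so $b=\re^{\ri mz}B_{V_1}h$ there. For $|z|\geq r$ we use \eqref{eq:loc} with $S=B_{V_0}$. Lemma \ref{lem:loc} thus shows that $\|b\|_{L^2(\T)}\lesssim\cE$. From \eqref{eq:U}, $\|b\|_{H^2(\T)}\lesssim k^C$. By interpolation, $\|b\|_{H^1(\T)}$ is negligible. Therefore
\[
\widetilde U(z,y):=U(z,y)-\frac{y}{W+g(z)}\,b(z)
\]
vanishes on $\partial\cD$, and $\|\widetilde U-U\|_{H^1(\cD)}$ is negligible.

For $\Phi\in C^\infty(\overline\cD)$, Green's identity and \eqref{eq:cauchy} give
\[
\int_\cD\big(\nabla U\cdot\nabla\bar\Phi-k^2U\bar\Phi\big)
=\lambda\int_\T\re^{\ri mz}(A_{V_0}h)\,\bar\Phi(z,W+g(z))\rd z-\int_\T\partial_yU(z,0)\,\bar\Phi(z,0)\rd z .
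\]
Suppose that $\Phi$ vanishes on the two arcs
\begin{equation}\label{eq:arcs}
\{(z,W+G(z)):|z|\leq r\},\qquad\{(z,0):|z-z_0|\leq r\}.
\end{equation}
Apply \eqref{eq:loc} with $S=A_{V_0}$ and, in view of \eqref{eq:bottom}, with $S=\gamma$. The trace inequality on $\cD$ holds uniformly in $q$, as one sees by integrating along the segments $z=\text{const}$. We obtain
\begin{equation}\label{eq:weak}
\Big|\int_\cD\big(\nabla\widetilde U\cdot\nabla\bar\Phi-k^2\widetilde U\bar\Phi\big)\Big|\leq(\text{negligible})\cdot\|\Phi\|_{H^1(\cD)} .
\end{equation}

\paragraph{Step 2: the method of images.} Let $Q_i$ be the trapezoids of the folding, let $\iota_i:=\iota|_{Q_i}$, and let $o_i=\pm1$ be the orientation of $\iota_i$. For a function $F$ on $\T\times J$, set
\[
\iota_*F:=\sum_io_i\,F\circ\iota_i^{-1},
\]
where each term is extended by zero outside $\iota(Q_i)$.

If $F$ is Lipschitz with compact support, then $\iota_*F$ is Lipschitz on $\R^2$. By a partition of unity it suffices to check this when $F$ is supported inside a trapezoid or near a point of a crease. The first case is clear. In the second, up to an isometry, $\iota_*F$ is zero on one side of the crease, and on the other side it is the difference between $F$ and its reflection. That difference vanishes on the crease.

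Extend $\widetilde U$ by zero and let $v:=\iota_*\widetilde U$. Then $v$ is Lipschitz and supported in $\iota(\overline\cD)\subset\overline\Omega$, so $v\in H_0^1(\Omega)$. Given $\varphi\in C_c^\infty(\Omega)$, define $\Phi:=o_i\,\varphi\circ\iota$ on $Q_i$. By Definition \ref{def:band}, $\Phi$ vanishes near the creases in $\overline\cD$ and on the arcs \eqref{eq:arcs}. In particular $\Phi\in C^\infty(\overline\cD)$, and $\|\Phi\|_{H^1(\cD)}\lesssim\|\varphi\|_{H^1(\Omega)}$. A change of variables on each trapezoid gives
\[
\int_\Omega\big(\nabla v\cdot\nabla\bar\varphi-k^2v\bar\varphi\big)=\int_\cD\big(\nabla\widetilde U\cdot\nabla\bar\Phi-k^2\widetilde U\bar\Phi\big).
\]
By \eqref{eq:weak}, $(\Delta+k^2)v$ is negligible in $H^{-1}(\Omega)$.

\paragraph{Step 3: the folded pieces do not cancel.} Write $U=\re^{\ri mz}E$. On $\T\times(0,W)$, \eqref{eq:U} and Parseval's identity give
\[
\|E\|_{L^2}^2=W/2+o(1),\qquad\|\nabla E\|_{L^2}\lesssim\lambda .
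\]
Also $|E|^2\lesssim N$ everywhere. The part of $\cD$ with $y>W$ has area $O(1/\lambda)$, so $v=\iota_*(1_{0<y<W}U)+o(1)$ in $L^2$.

The $i$th term in $\iota_*(1_{0<y<W}U)$ is $\re^{\ri m\,\omega_i\cdot x}$ times an isometric copy of $E$ and a constant of modulus one, where $\omega_i:=\partial_z\iota|_{Q_i}$. Two different terms overlap in a fixed convex polygon, and $\omega_i\neq\omega_{i'}$. One integration by parts bounds their inner product by $C(N+\lambda)/m=o(1)$. Hence
\[
\|v\|_{L^2(\Omega)}^2=W/2+o(1).
\]

\paragraph{Step 4: an error in $L^2$.} Let $w\in H_0^1(\Omega)$ solve $(1-\Delta)w=(\Delta+k^2)v$. By Step 2, $\|w\|_{H^1(\Omega)}$ is negligible. Fix $\theta\in C_c^\infty(\cU)$ equal to $1$ near the band. For large $q$ it equals $1$ near the support of $v$. Then $u:=v+\theta w\in H^1_0(\Omega)$ is supported in $\cU$, and
\[
(\Delta+k^2)u=(1+k^2)\theta w+[\Delta,\theta]w
\]
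is negligible in $L^2(\Omega)$. By Step 3, $\|u\|_{L^2}^2\to W/2$. Normalising $u$, and letting $q$ run through the large integers satisfying \eqref{eq:parity}, proves Theorem \ref{thm:quasi}.\qed

\section{Proofs of Theorem \ref{thm:main}(b) and Corollary \ref{cor:main}}\label{sec:three}

\subsection{A grazed band between three convex bodies}

Example \ref{ex:four} uses a different body on each edge of the band. To save one body, we fold the band so that both of its edges graze the same one.

\begin{lemma}\label{lem:three}
For every positive even $p$ there are three pairwise disjoint $C^\infty$ convex bodies in $\R^2$ whose exterior contains a grazed band of order $p$.
\end{lemma}

\begin{proof}
A prime denotes reflection in the $x_1$-axis.

\emph{The central ray.} Let $\mathcal C$ be the wedge $\{3|x_2|<x_1+715\}$, and let
\[
P_0=(0,0),\quad P_1=(-88,209),\quad P_2=(26,-247),\quad P_3=(42,-234),\quad P_*=(7,-171).
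\]
The points $P_1$ and $P_2$ lie on the upper and lower sides of $\mathcal C$, and the other three lie inside it. The point $P_*$ is interior to the segment $P_1P_2$. The segments $P_0P_1$, $P_1P_2$ and $P_2P_3$ have directions $(-8,19)$, $(1,-4)$ and $(16,13)$.

Reflections in the upper and lower sides act on directions by $\frac15\left(\begin{smallmatrix}4&\pm3\\\pm3&-4\end{smallmatrix}\right)$, so the law of reflection holds at $P_1$ and $P_2$. Put a vertical mirror at $P_0$, and put mirrors perpendicular to the path at $P_3$ and $P_3'$. Then the path
\begin{equation}\label{eq:path}
P_3'\to P_2'\to P_1'\to P_0\to P_1\to P_2\to P_3,
\end{equation}
followed by its reversal, is a closed ray. Its twelve directions are distinct.

\emph{The bodies.} Let $K_1\subset\{x_2>0\}$ be a smooth convex body lying above the upper side of $\mathcal C$, whose boundary contains the part of that side with $-100\leq x_1\leq50$. Let $K_2:=K_1'$.

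To define the third body, consider the affine functions
\[
\ell_0=x_1,\qquad\ell_*=4x_1+x_2+143,\qquad\ell_3=16x_1+13x_2+2370,
\]
and the reflections $\ell_*'$, $\ell_3'$ of the last two. The line $\{\ell_*=0\}$ contains $P_1P_2$. The values of $\ell_0$, $\ell_*$ and $\ell_3$ at the points $(P_0,P_*,P_3)$ are, respectively,
\[
(0,7,42),\qquad(143,0,77),\qquad(2370,259,0),
\]
and their values at $P_*'$ and $P_3'$ are positive. By symmetry, each of the five functions vanishes at its own point and is positive at the other four.

Centre a short segment of the corresponding zero line at each of $P_0$, $P_*$, $P_3$ and $P_3'$. At $P_*'$ take instead a short arc of the graph of $t^p$ over the zero line, curving into $\{\ell_*'>0\}$. Then choose $W>0$ much smaller than the lengths of these five arcs. Translate the arcs at $P_*$ and $P_*'$ by the distance $W/2$ in the directions $\nabla\ell_*$ and $\nabla\ell_*'$.

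By the strict inequalities above, the boundary of the convex hull of the five arcs consists of the arcs themselves and five joining segments. This hull is a compact subset of $\mathcal C$. Rounding its corners from within, we obtain a $C^\infty$ convex body $K_3$ whose boundary contains the middle half of each arc. It is disjoint from $K_1$ and $K_2$, and
\begin{equation}\label{eq:K3}
K_3\subset\{\ell_0\geq0,\ \ell_3\geq0,\ \ell_3'\geq0,\ \ell_*\geq\sqrt{17}\,W/2,\ \ell_*'\geq\sqrt{17}\,W/2\}.
\end{equation}

\emph{The band.} The closed rays parallel to \eqref{eq:path} and near it define a folding. Take as the band those at distance at most $W/2$ from \eqref{eq:path}. Its creases lie on flat parts of the three boundaries. Each of its trapezoids lies in $\overline{\mathcal C}$, and so avoids the interiors of $K_1$ and $K_2$. The trapezoids along $P_0P_1$, $P_1P_2$ and $P_2P_3$ lie in $\{\ell_0\leq0\}$, $\{\ell_*\leq\sqrt{17}\,W/2\}$ and $\{\ell_3\leq0\}$ respectively. By \eqref{eq:K3}, they and their reflections avoid the interior of $K_3$. This proves (i) of Definition \ref{def:band}.

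One edge of the band touches the curved arc near $P_*'$. Call this edge $y=W$, and let $z=0$ at the contact on the outward path \eqref{eq:path}. Then (iii) holds.

Reflection in the $x_1$-axis maps the band to itself and reverses the crease at $P_0$, so it exchanges the two edges. Hence it is the edge $y=0$ that runs along the flat arc near $P_*$. Dilate so that the period is $2\pi$, and let $a$ be the distance along the path from $P_3'$ to $P_*'$. Then $P_3$ is reached at $z=\pi-a$, and $P_*$ is passed on the return journey at $z=\pi$. So (ii) holds with $z_0=\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Choose an even $p\geq8$ with $\sigma<\sigma_p$, and take the bodies of Lemma \ref{lem:three}. Let $u_j$ be given by Theorem \ref{thm:quasi}, and set $f_j:=-(\Delta+k_j^2)u_j$. Since $u_j$ has compact support it is outgoing, so $u_j=R(k_j)f_j$. If $\chi=1$ on $\cU$, then
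\[
\|\chi R(k_j)\chi\|\geq\|u_j\|/\|f_j\|\geq\exp(k_j^\sigma).\qedhere
\]
\end{proof}

\begin{remark}[Three dimensions]\label{rem:3d}
Place the three cylinders $K_i\times[0,1]$ between two large rectangular blocks with faces in the planes $x_3=0$ and $x_3=1$. The functions $u_j(x_1,x_2)\sin(\pi x_3)$, $0<x_3<1$, are quasimodes with wavenumbers $(k_j^2+\pi^2)^{1/2}$. Thus stretched-exponential growth also occurs for a Lipschitz obstacle in $\R^3$ that is a union of five convex bodies.
\end{remark}

\subsection{Proof of Corollary \ref{cor:main}}

Apply Theorem \ref{thm:quasi} with an exponent $\sigma'\in(\sigma,\sigma_p)$, so that powers of $k$ can be absorbed. Take $\cU\subset B_R\cap\{\chi=1\}$, and let $f_j$ be as above.

(i) We use the theorem of Tang and Zworski \cite{TaZw}; see also \cite{St}. It states that normalised quasimodes supported in a fixed compact set, with errors at most $\epsilon_j$, where $\re^{-Ck_j}\leq\epsilon_j=O(k_j^{-\infty})$, give resonances $\zeta_j$ with $|\Re\zeta_j-k_j|\leq1$ and $|\Im\zeta_j|\leq k_j^{C'}\epsilon_j$ for large $j$. Take $\epsilon_j=\exp(-k_j^{\sigma'})$.

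(ii) For $\omega\geq0$ we have $|\cos t\omega-\cos tk|\leq t|\omega^2-k^2|/k$. Choose $t_j\in2\pi k_j^{-1}\Z$ with $t_j\asymp\exp(k_j^\sigma)$. By the spectral theorem, $\|\cos(t_j\sqrt{-\Delta})u_j-u_j\|\to0$. The function $(1-\Delta)u_j$ is supported in $\cU$ and has norm $O(k_j^2)$. So the operator in (ii) has norm $\gtrsim k_j^{-2}\asymp(\log t_j)^{-2/\sigma}$ at $t=t_j$.

(iii) The sesquilinear form of the variational problem, evaluated at $(u_j,v)$, equals $\int f_j\bar v$. Hence $\beta_R\leq k_j^{-2}\|f_j\|$.

For the integral operator, let $u^i$ be the free-space outgoing solution with source $f_j$, and let $\mathcal S_k$ be the single-layer potential. Green's representation formula and the jump relations give, with $k=k_j$,
\[
u_j=u^i-\mathcal S_k\partial_nu_j,\qquad A'_{k,\eta}\partial_nu_j=\partial_nu^i-\ri\eta u^i;
\]
see \cite{BCGLL}, where this argument is used for elliptic cavities. We have $\|u^i\|_{H^2(B_R)}\lesssim k^C\|f_j\|$ and $\|\mathcal S_k\|_{L^2(\Gamma)\to L^2(B_R)}\lesssim k^C$. The first identity therefore gives $\|\partial_nu_j\|_{L^2(\Gamma)}\gtrsim k^{-C}$. The second gives $\|A'_{k,\eta}\partial_nu_j\|_{L^2(\Gamma)}\lesssim k^{C+1}\|f_j\|$, and the claim follows.\qed

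\section{Proof of Theorem \ref{thm:main}(a) on two convex bodies}\label{sec:two}

Choose coordinates $x=(x_1,x')$ so that a closest pair of points of the two bodies is $\pm ae_1\in K_\pm$, with $a>0$. By convexity, $K_\pm\subset\{\pm x_1\geq a\}$. Let $B_{R_0}$ contain both bodies and the support of $\chi$, and put $R:=20R_0$. Since $a\leq R_0$, there is a smooth radial function $\psi=\psi(|x|)$ with
\[
\psi=0\ \text{ on }B_{R_0},\qquad\psi=1\ \text{ outside }B_{R/2},\qquad0\leq\psi'\leq\frac1{8a}.
\]
Let $\tau(x_1):=\max\{-a,\min\{x_1,a\}\}$, and define the Lipschitz vector field
\[
Z(x):=x-(1-\psi^2)\,\tau(x_1)\,e_1 .
\]
Near $\partial B_R$ we have $Z=x$. On $\partial K_\pm$ we have $Z=x\mp ae_1$, and so $Z\cdot n\geq0$, because $K_\pm$ is convex and contains $\pm ae_1$. Thus Lemma \ref{lem:mor} applies to $u=R(k)f$ whenever $f$ is supported in $B_{R_0}$.

Set
\[
\nu:=\partial_1Z_1=1-(1-\psi^2)\tau'+2\psi\psi'\frac{x_1\tau}{|x|}.
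\]
Since $0\leq\tau'\leq1$ and $0\leq x_1\tau\leq a|x|$, we have almost everywhere
\[
\psi^2\leq\nu\leq\tfrac54,\qquad|\nabla_{x'}Z_1|\leq\tfrac14\psi,\qquad\nabla\cdot Z=d-1+\nu .
\]
The integrand on the left of \eqref{eq:mor} equals
\[
\nu\big(|\partial_1u|^2+k^2|u|^2\big)+(2-\nu)|\nabla_{x'}u|^2+2\Re\big((\nabla_{x'}Z_1\cdot\nabla_{x'}u)\,\overline{\partial_1u}\big).
\]
The last term has modulus at most $\frac14\psi^2|\partial_1u|^2+\frac14|\nabla_{x'}u|^2$. So the integrand is at least $\frac12|\nabla_{x'}u|^2+k^2\psi^2|u|^2$. With norms in $L^2(\Omega_R)$ and $k\geq k_0$, \eqref{eq:mor} and \eqref{eq:green} now give
\begin{equation}\label{eq:two}
\|\nabla_{x'}u\|^2+k^2\|\psi u\|^2\lesssim\|f\|\big(k\|u\|+\|f\|\big).
\end{equation}

Extend $u$ by zero into the obstacle, and take $\theta\in C_c^\infty(B_R)$ equal to $1$ on $B_{R/2}$. Then $\psi=1$ on the supports of $1-\theta$ and $\nabla\theta$. Poincar\'e's inequality in the variable $x_d$ gives
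\[
\|u\|\leq\|\theta u\|+\|(1-\theta)u\|\lesssim\|\partial_d(\theta u)\|+\|\psi u\|\lesssim\|\nabla_{x'}u\|+\|\psi u\|.
\]
Combining this with \eqref{eq:two}, we find $\|u\|^2\lesssim k\|f\|\|u\|+\|f\|^2$. Hence $\|u\|\lesssim k\|f\|$, which is the required bound.\qed

\end{document}
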